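# Hofer's metric has infinite diameter on every closed symplectic manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the group of Hamiltonian diffeomorphisms of every closed symplectic manifold has infinite Hofer diameter. In dimension at least four, it contains quasi-flats of every rank, and its undistorted elements form a Hofer-open and Hofer-dense set. The main step is to show that spectral invariants over fields of different characteristic are independent of one another.

## 1. Introduction

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, $n\ge1$. The Hofer norm $\|\varphi\|$ of $\varphi\in\mathrm{Ham}(M)$ is the infimum of
$$\operatorname{len}(H)=\int_0^1(\max H_t-\min H_t)\,dt$$
over all Hamiltonians $H$ with time-one map $\varphi$. We call $\varphi$ *undistorted* if $\lim\|\varphi^N\|/N>0$.

Kislev [Ki] proved that a $C^1$-generic element of the universal cover of $\mathrm{Ham}(M)$ is undistorted, under conditions on $H^1(M)$ and the Chern classes. To pass to $\mathrm{Ham}(M)$, he also needs an asymptotic spectral invariant that descends. For general $M$ it was not known whether $\mathrm{Ham}(M)$ has a single undistorted element, or even whether its Hofer norm is unbounded. The latter is the Hofer diameter conjecture [MS1, Problem 20].

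**Previous results.** Ostrover [Os] proved that the universal cover always has infinite diameter. For $\mathrm{Ham}(M)$ itself, the known cases include:

- surfaces [LM, Po], symplectically aspherical manifolds [Sc, Os], and $\mathbb{CP}^n$ [EP];
- manifolds satisfying certain conditions on quantum homology or the minimal Chern number [Mc];
- manifolds with special Lagrangian submanifolds or special autonomous flows [Py, U2].

Quasi-flats of every rank were known in several of these cases [Py, U2, CHS, PS]. McDuff [Mc] singled out the monotone one-point blow-up of $\mathbb{CP}^2$ as a case beyond her methods.

Kawamoto and Shelukhin [KS] showed that the integral spectral norm $\gamma_{\mathbb Z}\le\|\cdot\|$ is unbounded on $\mathrm{Ham}(\mathbb{CP}^n)$ for $n\ge2$. Jo and Kang [JK] recently extended this to a class of monotone manifolds. They record the Hofer diameter conjecture as open, and suggest that $\gamma_{\mathbb Z}$ might always be unbounded.

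**Theorem A.** *The group $\mathrm{Ham}(M)$ has infinite Hofer diameter. If $\dim M\ge4$, then moreover:*

1. *The undistorted elements form an open and dense subset of $\mathrm{Ham}(M)$ in the Hofer topology.*
2. *For every $m$ there are $\varphi_1,\dots,\varphi_m\in\mathrm{Ham}(M)$ and $C>0$ such that $\Phi(a)=\varphi_1^{a_1}\cdots\varphi_m^{a_m}$ satisfies, for all $a,a'\in\mathbb Z^m$,*
$$\tfrac12|a-a'|_\infty\le\gamma_{\mathbb Z}\big(\Phi(a)\Phi(a')^{-1}\big)\le\|\Phi(a)\Phi(a')^{-1}\|\le C|a-a'|_\infty .$$

The case of surfaces is known, so **we assume $n\ge2$ from now on**. Part 1 has no hypothesis on $M$, but it uses the Hofer topology, so it does not contain Kislev's $C^1$-density statement.

Throughout, $k$ ranges over the prime fields $\mathbb Q,\mathbb F_2,\mathbb F_3,\dots$, and $c_k$ is the spectral invariant of the fundamental class over $k$. Hamiltonians form a group under composition of flows. We write
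$$g\preceq_k h\quad\text{if}\quad c_k(gh^{-1})\le0 .$$

**Theorem B (independence of characteristics).** *Let $\dim M\ge4$, let $p$ be a prime, $H$ a Hamiltonian and $\varepsilon>0$. There is a Hamiltonian $g$ with*
$$H-\varepsilon\preceq_{\mathbb F_p}g\preceq_{\mathbb F_p}H+\varepsilon,\qquad -\varepsilon\preceq_k g\preceq_k\varepsilon\quad\text{for all }k\ne\mathbb F_p .$$

For $H=1$, the spectral invariants of $g$ are near $1$ over $\mathbb F_p$ and near $0$ over $\mathbb Q$. Changing the path that generates a diffeomorphism can shift its spectral invariants, which is the usual obstacle to lower bounds on $\mathrm{Ham}(M)$. We show by an integrality argument that such a change cannot remove a discrepancy between two characteristics.

**Outline and credits.** Section 4 constructs a Lagrangian that is spectrally close to a given graph over $\mathbb F_p$, and to the zero section over every other prime field. Sections 5 and 6 place copies of it along a fine family of Lagrangian discs whose complement in a Darboux box has small displacement energy. Section 7 treats loops.

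Dependence on the coefficient field was observed for minimax values by Laudenbach and Wei [W], and for spectral invariants in [KS]. Our strategy was suggested by the prime-localized subdomains of Lazarev and Sylvan [LSy] and by Biran's Lagrangian barriers [B].

**Foundations.** We use Hamiltonian Floer theory over $\mathbb Z$, as stated in Section 2. It is classical for semipositive manifolds, which include all monotone manifolds and all manifolds of dimension at most six. For general $M$ we rely on its construction in the preprints of Bai and Xu [BX1, BX2].

## 2. Floer-theoretic input

Our conventions are $\iota_{X_H}\omega=-dH$, $\omega=dx\wedge dy$ on $\mathbb R^{2n}$, and $\mathcal A=\int H\,dt-\int\omega$ for the action of a capped orbit.

Let $\mathcal H$ be the group of all smooth functions on $[0,1]\times M$, with product
$$(gh)_t=g_t+h_t\circ(\phi_g^t)^{-1}.$$
Products, powers and inverses of Hamiltonians refer to this group. Hamiltonians are not normalized. Constants are central, and $\operatorname{len}$ is subadditive.

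For a ring $R$, let $\Lambda_R$ be the ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in R$ and $\lambda_i\to+\infty$. Write $\operatorname{val}$ for the lowest exponent. We use the following properties [HS, MS2, Oh, U1, BX1, BX2].

**(F1)** A nondegenerate $H$ has a filtered Floer complex, free over $\Lambda_{\mathbb Z}$ on its contractible one-periodic orbits. Once cappings are chosen, $T^\lambda x$ has action $\mathcal A(x)-\lambda$. There are continuation maps and PSS equivalences from the Morse complex, compatible on homology. Their matrix coefficients, and those of the differential, count moduli spaces of stable solutions of virtual dimension zero. Empty spaces contribute zero. Other coefficient rings are obtained by base change.

**(F2)** If such a moduli space consists of regular unbroken solutions without bubbles, its count is the usual signed count. In the Bai–Xu construction this holds because their transversality condition is ordinary transversality where the isotropy is trivial.

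**(F3)** For $0\ne a\in H_*(M;\Lambda_k)$, the spectral invariant $c_k(a,g)$ depends only on the homotopy class of the path $\phi_g^t$ and on $\iint g\,\omega^n dt$. It is conjugation invariant, and it is an action value when $g$ is nondegenerate. With $c_k(g)=c_k([M],g)$,
$$c_k(a,0)=-\operatorname{val}a,\qquad c_k(a,gh)\le c_k(a,g)+c_k(h),$$
$$c_k(a,g)-c_k(a,h)\le\int_0^1\max(g_t-h_t)\,dt .$$

The integral invariant satisfies $c_k(g)\le c_{\mathbb Z}(g)\le\int\max g_t\,dt$. By definition, $\gamma_{\mathbb Z}(\varphi)$ is the infimum of $c_{\mathbb Z}(g)+c_{\mathbb Z}(g^{-1})$ over all $g$ generating $\varphi$.

By (F3), $\preceq_k$ is a preorder extending the pointwise order. Inequalities can be multiplied, and inversion reverses them. Also, $g\preceq_k h+\varepsilon$ means exactly $c_k(gh^{-1})\le\varepsilon$.

We recall the energy–capacity inequality. If $\phi_F^1$ displaces the support of $g$, then
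$$-\operatorname{len}F\preceq_k g\preceq_k\operatorname{len}F. \tag{2.1}$$
Indeed, we may take $F$ nondegenerate. The action spectrum of $(sg)F$ is countable and independent of $s$, so $c_k(gF)=c_k(F)$. Thus $c_k(g)\le c_k(F)+c_k(F^{-1})\le\operatorname{len}F$. The same applies to $g^{-1}$.

## 3. Generating functions

Let $D\subset\mathbb R^n$ be an open ball centred at $0$, regarded also as a subset of a large torus $\mathbb T^n$. Let $L=\{y=0\}$ be the zero section. Write $\mathcal H_c(U)$ for the group of Hamiltonians compactly supported in $U$. We use the same letter for such a Hamiltonian and its time-one map.

Let $X$ be a torus or a point. A smooth function $S(x,\xi)$ on $X\times\mathbb R^d$ is *admissible* if, for some nondegenerate quadratic form $Q(\xi)$, the difference $S-Q$ and its first derivatives are bounded. Let $c_k^+(S)$ and $c_k^-(S)$ be the minimax values of the top and bottom classes of
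$$H_*(X\times\mathbb R^d,\{S\ll0\};k)\cong H_{*-\operatorname{ind}Q}(X;k).$$
When $X$ is a point we write $c_k(S)$.

These numbers are critical values. They are monotone and 1-Lipschitz for the uniform norm. They are also continuous in smooth families with fixed $Q$ and uniform bounds, as one sees by cutting off $S-Q$ far out. By Sard's theorem, they are constant in such a family if its set of critical values is constant.

Put $(S\oplus S')(x,\xi,\xi')=S(x,\xi)+S'(x,\xi')$ and
$$\operatorname{dist}(S,S')=\sup_{R,k,\pm}\big|c_k^\pm(R\oplus S)-c_k^\pm(R\oplus S')\big|,$$
where $R$ ranges over admissible functions. We use four standard facts.

**(G1)** [LSi, V1, Th] For $\theta\in\mathcal H_c(T^*D)$, the Lagrangian $\theta L$ has an admissible generating function $S_\theta$, normalized to have critical value $0$ outside $D$. Any two such functions are at distance zero. The numbers $\ell_k^\pm(\theta)=c_k^\pm(S_\theta)$ satisfy $\ell_k^+(\theta^{-1})=-\ell_k^-(\theta)$.

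**(G2)** [V1] For $\theta\in\mathcal H_c(\mathbb R^{2n})$, write $\theta(x,y)=(X,Y)$. Its graph
$$\{(X,y;\,Y-y,\,x-X)\}\subset T^*\mathbb R^{2n}$$
has a normalized admissible generating function $\Sigma_\theta(X,y,\zeta)$. We may take it independent of $(X,y)$ outside any given neighbourhood of a compact convex set containing the support, by pulling back under a map that collapses the exterior to infinity. Thus $\Sigma_\theta$ descends to every large torus $\mathbb T^{2n}$. The number $c_k^{\rm loc}(\theta)=c_k^+(\Sigma_\theta)$ is independent of that torus and is conjugation invariant. The restriction $\Sigma_\theta(X,0,\zeta)$ generates $\theta L$.

**(G3)** [Ch] If $S$ generates $L'$, then $\theta L'$ is generated by
$$(\theta*S)(X;y,v,\zeta,\xi)=S(X-v,\xi)+\Sigma_\theta(X,y,\zeta)+y\cdot v .$$
This operation is 1-Lipschitz in $S$ for the uniform norm.

**(G4)** [V2, MO] On a large flat torus containing the support of $\theta$, the Floer invariant $c_k(\theta)$ equals $c_k^{\rm loc}(\theta)$.

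The comparison in (G4) is often written modulo 2, but we also need it with signs. It is built from continuation maps, which can be coherently oriented because the Lagrangians involved are tori. The resulting orientations could differ from the Morse orientations only by a sign local system on $\mathbb T^{2n}$. That system is trivial, since otherwise the total rational homology would vanish.

**Lemma 3.1.** *Let $D'\subset D$ be a ball and $\theta\in\mathcal H_c(T^*D')$. If an admissible function $S(x,\xi)$ is independent of $x$ on $D'$, then $\operatorname{dist}(\theta*S,\;S\oplus S_\theta)=0$.*

*Proof.* Consider
$$F_s=S(X-sv,\xi)+\Sigma_\theta(X,y,\zeta)+y\cdot v,\qquad 0\le s\le1 .$$
At a fibre-critical point we have $y=s\,\partial_xS(X-sv,\xi)$ and $v=X-x$, where $\theta(x,y)=(X,Y)$.

If $X\notin D'$, then $v=0$ and $(F_s,\partial_XF_s)=(S,\partial_xS)(X,\xi)$. If $X\in D'$, then $x$ and $X-sv$ lie in $D'$. Hence $y=0$, and neither the remaining equations nor $(F_s,\partial_XF_s)$ depend on $s$.

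So the critical values of $R\oplus F_s$ are independent of $s$, for every $R$. Finally, $F_1=\theta*S$ and $F_0=S\oplus(\theta*0)$. ∎

## 4. The local construction

Fix a prime $p$. Put $s_k=1$ if $k=\mathbb F_p$, and $s_k=0$ otherwise.

### 4.1. One fibre that detects $p$

**Lemma 4.1.** *There is $\theta\in\mathcal H_c(T^*D)$ such that $\theta L$ has a normalized generating function $S$ with the following properties. It is independent of $x$ outside a compact subset of $D$, the function $P=S(0,\cdot)$ is Morse, and $c_k(P)=s_k$ for every $k$.*

*Proof.* **Step 1: a flow problem.** A *flow* on a graph with two terminals is a 1-cycle relative to the terminals. A *bridge* is the graph with entry $a$, exit $b$, further vertices $l,r$, and edges $al,ar,lb,rb,lr$. We call $lr$ its rung.

Let $\mathcal X$ be the plane graph consisting of an edge $e_*$ followed in series by $p-1$ bridges. The *flux* of a flow is its coefficient on $e_*$. Define paths $\alpha_1,\dots,\alpha_p$ between the terminals as follows. In the $j$th bridge:

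- $\alpha_j$ follows $a,l,r,b$;
- $\alpha_{j+1}$ follows $a,r,l,b$;
- every other path follows $a,l,b$.

For $i\ge1$, say that an edge *blocks* $i$ if it is not on $\alpha_i$. Say that it blocks $0$ if it is a rung.

A *system* is a tuple of $k$-valued flows $(\phi_0,\dots,\phi_p)$ with $\phi_0=\phi_1+\dots+\phi_p$. It is *unblocked* if each $\phi_i$ vanishes on the edges blocking $i$. In an unblocked system, $\phi_i=a_i\alpha_i$ for $i\ge1$, and the $j$th rung forces $a_j=a_{j+1}$. The flux of $\phi_0$ is then $pa_1$. Conversely, equal $a_i$ give an unblocked system. Therefore:

$(*)$ *An unblocked system with $\operatorname{flux}\phi_0\neq0$ exists if and only if $k\ne\mathbb F_p$.*

Subdivide the edges other than $e_*$, distributing the blocked indices among the pieces, so that each edge blocks at most one index. This does not affect $(*)$.

Let $\mathcal Y$ consist of $p$ parallel edges, labelled $1,\dots,p$, followed in series by an edge labelled $0$. Systems are exactly the elements of the tensor product of the spaces of flows on $\mathcal X$ and $\mathcal Y$.

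**Step 2: a Morse function.** Let $Q_0=-q_1^2+q_2^2+\dots+q_n^2$. There is a Morse function $f$ on $\mathbb R^n$, equal to $Q_0$ outside a compact set, with the following critical points:

- index $0$ and value $-1$, one for each non-terminal vertex of $\mathcal X$;
- index $1$ and value $0$, one for each edge;
- index $2$ and value $2$, one for each bounded face.

Its Morse complex is the corresponding cellular complex relative to the terminals. To construct $f$ for $n=2$, thicken the terminals to the two components of $\{Q_0\le-3\}$ and the other cells to handles. This gives a handle decomposition of $\{Q_0\le3\}$. For $n>2$, multiply the resulting perturbation of $Q_0$ by a slowly varying radial cutoff in $(q_3,\dots,q_n)$.

Let $f'$ be the analogous function for $\mathcal Y$. Since $n\ge2$, compactly supported diffeomorphisms let us put the index-one points of each function at arbitrary distinct positions.

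Choose distinct unit vectors $v_0,\dots,v_p$, and $t\in(0,1)$ with $v_i\cdot v_j<t$ for $i\ne j$. Put the critical point of $f'$ for edge $i$ at $v_i$. Put the critical point $q_e$ of $f$ for edge $e$ at $tv_0$ if $e=e_*$, very near $v_i$ if $e$ blocks $i$, and very near $0$ otherwise. Then
$$q_e\cdot v_i\;\begin{cases}>t&\text{if $e$ blocks $i$},\\ =t&\text{if }(e,i)=(e_*,0),\\ <t&\text{otherwise.}\end{cases}\tag{4.1}$$

For small $\tau>0$, set
$$P(q,q')=f(q)+f'(q')+\tau\,q\cdot q'.$$
The bounded gradient lines stay in a fixed compact set. By stability of Morse–Smale complexes, the Morse complex of $P$ is the tensor product of those of $f$ and $f'$. Its homology is $k$, in degree two.

The generator $(e,i)$ has critical value $\tau q_e\cdot v_i+O(\tau^2)$. All other generators of degree two have values near $1$. Cycles made of the generators $(e,i)$ are exactly the systems. Such a cycle is homologically nontrivial exactly when its coefficient on $(e_*,0)$, which is $\operatorname{flux}\phi_0$, is nonzero.

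By $(*)$ and (4.1), $c_k(P)$ is the critical value of $(e_*,0)$ for every $k\ne\mathbb F_p$, and $c_{\mathbb F_p}(P)$ is strictly larger.

**Step 3: an embedded Lagrangian.** Put $f_s=Q_0+s(f-Q_0)$ for $0\le s\le 1$, and define $f'_s$ similarly. With fibre variable $w=(q,q')$, the function
$$f_s(q)+f_s'(q')+\tau q\cdot q'+x\cdot q'$$
generates the Lagrangian
$$y=q'=-\tau^{-1}\nabla f_s(q),\qquad x=-\nabla f_s'(q')-\tau q .$$
It is parametrized by $q$. It is embedded, because $(x,y)$ determines $q$ smoothly. For large $|q|$ it is independent of $s$.

The form $Q(w)=Q_0(q)+Q_0(q')+\tau q\cdot q'$ is nondegenerate. Completing the square turns the function above into
$$Q_1(x)+Q(w)+s\,h(w+Ax),$$
where $Q_1$ is quadratic, $A$ is linear and $h=P-Q$.

Delete $Q_1$. We obtain an exact isotopy of embedded Lagrangians, starting at $L$ and equal to $L$ outside a compact set. It extends to a compactly supported Hamiltonian isotopy. For large $|x|$ and all $s$, the only fibre-critical point is $w=0$, and $h(w+Ax)$ vanishes near it. Thus the final Lagrangian is also generated by
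$$S=Q(w)+\chi(x)h(w+Ax),$$
where $\chi$ is a cutoff equal to $1$ on a large ball. We have $S(0,\cdot)=P$.

Add a multiple of $\chi(x)$ and multiply by a positive constant to arrange $c_k(S(0,\cdot))=s_k$. Finally, dilate the base to bring the support over $D$. ∎

### 4.2. Amplification

A *bump function* is a smooth, radial, radially nonincreasing function $u:D\to[0,1]$ with compact support, equal to $1$ near $0$.

**Proposition 4.2.** *For every bump function $u$ and $\delta>0$ there is $\sigma\in\mathcal H_c(T^*D)$ with*
$$|c_k^\pm(S_\sigma-s_ku)|\le\delta\quad\text{for all }k .$$

The idea is that minimax values add under tensor products, while finite bars do not get longer.

*Proof.* Take $S$ and $P$ from Lemma 4.1, and let $P_\infty$ be the fibre function outside $D$. It has one critical point, which is nondegenerate and has value $0$. Choose $C$ bounding $|S-Q|$ and the absolute values of the critical values of $P$.

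Fix $N$. Put $D_j=\{u>j/(N+2)\}$ for $j\ge1$, and $D_0=\mathbb T^n$. The sets $D_1,\dots,D_{N+1}$ are strictly nested balls, and the later ones are empty. On $D_j\setminus D_{j+1}$ we have $|Nu-j|\le2$.

**Step 1: realizing a fibrewise sum.** For $1\le j\le N$, let $S_j$ be $S/N$ with the base dilated so that $D$ becomes $D_j$. Choose a smooth radial map $r_j$ that collapses $D_{j+1}$ to $0$, is the identity outside $D_j$, and is a uniform limit of diffeomorphisms supported in $D_j$. Put $S_j^\flat(x,\xi)=S_j(r_j(x),\xi)$. Then:

- $S_j^\flat$ equals $P/N$ over $D_{j+1}$, and $P_\infty/N$ outside $D_j$;
- $S_j^\flat$ is a uniform limit of generating functions $S_{\theta_j}$ with $\theta_j\in\mathcal H_c(T^*D_j)$.

Choose $\theta_j$ with $|S_{\theta_j}-S_j^\flat|\le N^{-2}$. Put $\sigma_j=\theta_N\cdots\theta_j$, and let $\sigma_{N+1}$ be the identity. Since $\sigma_{j+1}$ is supported over $D_{j+1}$, (G3) and Lemma 3.1 give
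$$\operatorname{dist}(S_{\sigma_j},\,S_j^\flat\oplus S_{\sigma_{j+1}})\le N^{-2}.$$
So $\sigma=\sigma_1$ satisfies $\operatorname{dist}(S_\sigma,\bigoplus_jS_j^\flat)\le1/N$. It remains to bound $|c_k^\pm(F)|$ independently of $N$ and $k$, where
$$F=N\Big(\bigoplus_jS_j^\flat-s_ku\Big).$$

**Step 2: the estimate.** For open $A\subset\mathbb T^n$, let $F_A^t$ be the part of $\{F<t\}$ over $A$. Let $F_A^\infty$ be the whole space over $A$, and $F_A^{-\infty}$ a very low sublevel set. Say that $F$ is *$\lambda$-trivial over $A$* if the following maps vanish, with coefficients in $k$:
$$H_*(F_A^t,F_A^{-\infty})\to H_*(F_A^{t+\lambda},F_A^{-\infty})\qquad(t\le-\lambda),$$
$$H_*(F_A^\infty,F_A^t)\to H_*(F_A^\infty,F_A^{t+\lambda})\qquad(t\ge\lambda).$$

By the normal form for filtered complexes over a field, the Morse complex of $P$ splits into one generator at level $s_k$ and an acyclic summand. The latter has a contraction raising the filtration by at most $2C$. Now consider
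$$F_j=P^{\oplus j}\oplus P_\infty^{\oplus(N-j)}-js_k .$$
Its Morse complex is the sum of one generator at level $0$ and tensor products with at least one acyclic factor. Contracting just that factor raises the filtration by at most $2C$. By the Künneth formula, $F_j$ is $(2C+1)$-trivial over every open set.

The sets $A_j=D_{j-1}\setminus\overline{D}_{j+1}$, $1\le j\le N+2$, cover $\mathbb T^n$. Over $A_j$, only $S_{j-1}^\flat$ and $S_j^\flat$ can depend on $x$, and
$$|F-F_{\min(j,N)}|\le4C+3 .$$
Interleaving sublevel sets shows that $F$ is $\lambda$-trivial over every open subset of $A_j$, with $\lambda=10C+7$.

Let $U$ be the union of the $A_j$ with $j$ even, and $V$ the union of those with $j$ odd. Both are disjoint unions, so $F$ is $\lambda$-trivial over $U$, $V$ and $U\cap V$.

Apply Mayer–Vietoris to a class in $H_*(F^t,F^{-\infty})$ with $t\le-2\lambda$. Its boundary over $U\cap V$ dies at level $t+\lambda$. At that level the class therefore comes from $U$ and $V$, so it dies at level $t+2\lambda$. Hence $c_k^\pm(F)\ge-2\lambda$. In the same way, $H_*(F^\infty,F^\lambda)\to H_*(F^\infty,F^{3\lambda})$ vanishes, so $c_k^\pm(F)\le3\lambda$.

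Thus $|c_k^\pm(S_\sigma-s_ku)|\le(3\lambda+1)/N$. Take $N$ large. ∎

### 4.3. From Lagrangians to Hamiltonians

**Lemma 4.3.** *Given $\theta_1,\dots,\theta_r\in\mathcal H_c(T^*D)$ and $\delta>0$, there is $\pi\in\mathcal H_c(T^*D\setminus L)$ such that, for all $j$ and $k$,*
$$c_k^{\rm loc}(\theta_j\pi)\le\max(\ell_k^+(\theta_j),0)+\delta .$$

*Proof.* Choose a product of closed balls $K\subset T^*D$ that contains the supports, and outside which each $\Sigma_j=\Sigma_{\theta_j}$ is independent of $(X,y)$.

Choose a smooth function $E_0(y)\le0$ that vanishes near $0$ and is a very negative constant outside a small ball. By boundedness and uniform continuity of $\Sigma_j-Q$, we can arrange
$$\Sigma_j(X,y,\zeta)+E_0(y)\le\Sigma_j(X,0,\zeta)+\delta$$
everywhere. On every large torus, this gives $c_k^+(\Sigma_j+E_0)\le\ell_k^+(\theta_j)+\delta$.

Put $E(X,y)=E_0(y)\beta(y)\beta(X/R)$, where $R\ge1$ and $\beta$ is a cutoff equal to $1$ on a large ball. The functions $E$ and $E_0$ are nonpositive and agree near $K$. Along the linear path from $\Sigma_j+E_0$ to $\Sigma_j+E$, critical points outside $K$ have nonpositive values. So the positive critical values do not change, and
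$$c_k^+(\Sigma_j+E)\le\max(\ell_k^+(\theta_j),0)+\delta .$$

For large $R$ we have $\|\partial_X\partial_yE\|<1$. The equations
$$x=x'+\partial_yE(x',y),\qquad y'=y+\partial_XE(x',y)$$
then define a symplectomorphism $\pi(x,y)=(x',y')$. Replacing $E$ by $sE$ exhibits it as the time-one map of an element of $\mathcal H_c(\mathbb R^{2n}\setminus L)$.

If $x'$ lies in the ball where $\beta(\cdot/R)=1$, then $\pi$ only shifts $x$ by a function of $y$, and $\theta_j$ preserves the region over that ball. Otherwise, $\theta_j$ fixes $(x',y')$. In both cases the graph of $\theta_j\pi$ is the graph of $\theta_j$ translated by $dE$. Hence $\Sigma_j+E$ generates the graph of $\theta_j\pi$, which proves the inequality.

Finally, choose a compactly supported isotopy of $\mathbb R^n$ that fixes the projection of $K$ and moves the projection of $\operatorname{supp}\pi$ into $D$. Conjugate by its cotangent lift, cut off far away. This fixes each $\theta_j$ and moves $\pi$ into $\mathcal H_c(T^*D\setminus L)$. ∎

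**Proposition 4.4.** *Let $u$ be a bump function and $\delta>0$. There exist $h\in\mathcal H_c(T^*D)$, $\pi\in\mathcal H_c(T^*D\setminus L)$, and a cutoff $0\le\chi(y)\le1$ equal to $1$ for $|y|\le1+\max|\nabla u|$, with the following property. Put $\mu=u(x)\chi(y)$ and $\mu_k=s_k\mu$. Then, for all $k$,*
$$c_k^{\rm loc}(\mu_kh^{-1})\le\delta,\qquad c_k^{\rm loc}\big(h(\mu_k\pi)^{-1}\big)\le\delta .$$

*Proof.* Take $\sigma$ from Proposition 4.2 with error $\delta/2$. If $\chi=1$ on a large enough ball, then $\mu_k^{-1}\sigma L$ is generated by $S_\sigma-s_ku$. By (G1), both $\mu_k^{-1}\sigma$ and its inverse have $\ell_k^+\le\delta/2$.

Apply Lemma 4.3, with error $\delta/2$, to the four elements $\sigma^{\pm1}$ and $(\mu^{-1}\sigma)^{\pm1}$. It gives $\nu\in\mathcal H_c(T^*D\setminus L)$ with
$$c_k^{\rm loc}(\sigma^{-1}\mu_k\nu)\le\delta,\qquad c_k^{\rm loc}(\mu_k^{-1}\sigma\nu)\le\delta .$$
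Set $h=\sigma\nu^{-1}$ and $\pi=\nu^{-2}$, and use conjugation invariance. ∎

## 5. Transfer to a closed manifold

**Lemma 5.1.** *Fix disjoint Darboux balls in $M$, centred at $z_1,\dots,z_m$. Let $\xi\in\mathcal H_c(\mathbb R^{2n})$ and $\delta>0$. For small $b>0$, let $\xi_b\in\mathcal H$ equal $b\,\xi(t,z/\sqrt b)$ in each ball and zero elsewhere. For all sufficiently small $b$ and all $k$,*
$$c_k(\xi_b)\le b\,(c_k^{\rm loc}(\xi)+\delta).$$

*Proof.* After reparametrizing time, we may assume $\xi$ is periodic. Choose $J$ standard on the balls. Choose a Morse function $f\le0$ that equals $-|z|^2$ on each ball and has no other local maxima. Set
$$H^0=b^2f,\qquad H^1=b^2f+\xi_b .$$
Perturb $H^1$ and the linear homotopy from $H^0$ near the centres, by $O(b^2)$, so that the orbits are nondegenerate and the solutions contained in the balls are regular. Use the same data in every ball. We have $c_k(H^1)=c_k(\xi_b)+O(b^2)$.

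Every orbit lies within $O(\sqrt b)$ of a centre or is another critical point of $f$. With their small cappings, all orbits have action $O(b)$. Grade them so that critical points of $H^0$ have their Morse index. All orbits of degree at least $2n$ then lie near the centres.

**Low energy.** There is $\hbar>0$, independent of small $b$, such that every stable Floer, continuation or PSS solution of energy less than $\hbar$ has no bubbles and respects the small cappings.

Indeed, the Hamiltonian vector fields are $C^1$-bounded and tend uniformly to zero. So any sequence of solutions with $b\to0$ and energy tending to zero subconverges locally uniformly to a constant, after arbitrary shifts in $s$. Thus, for small $\hbar$ and $b$, all loops $v(s,\cdot)$ of such a solution $v$ have small diameter and can be contracted canonically.

Write $\partial_0$ and $\Psi_0$ for the low-energy parts of the differential $\partial$ and the continuation map $\Psi$. When $\partial$ or $\Psi$ is applied to a small-capped orbit, all remaining terms have action at most $-\hbar/2$. Likewise, the PSS image of $[M]$ in $CF(H^0)$ is represented by
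$$e=\sum n_iz_i+(\text{terms of action}\le-\hbar/2),\qquad n_i\in\mathbb Z .$$

**Confinement.** We claim that a low-energy Floer or continuation solution $v$ whose output is near a centre stays in that ball. This is the integrated maximum principle of [AS]; compare [GT].

Choose spheres around the centres, transverse to $v$ and enclosing the perturbations. Let $Z$ be the part of the cylinder mapped outside these spheres, and suppose $Z\neq\emptyset$. Then $\partial Z\ne\emptyset$. Put $\lambda=\frac12(x\,dy-y\,dx)$. Since $v$ respects the small cappings, Stokes' theorem gives
$$E(v|_Z)=\int_{\partial Z}(v^*\lambda-H^0dt)+A .$$
Here $A=H^0(x)\le0$ if the input is a critical point $x$ outside the balls, and $A=0$ otherwise.

On the spheres, $H^0=\lambda(X_{H^0})$. By the Floer equation, the boundary integrand is $\frac12\langle v,dv(\mathbf n)\rangle$, where $\mathbf n$ is the outward normal of $Z$. This is negative, so the energy is negative, a contradiction.

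For broken solutions, apply this successively from the output. Thus (F2) applies to the coefficients of $\partial_0$ and $\Psi_0$ with output of degree $2n$. They are ordinary counts inside a single ball, and do not depend on $M$.

**Comparison.** Make the same construction on a flat torus, with one ball centred at $z$. There $z$ is the only generator of degree $2n$ for $H^0$, so it represents the fundamental class up to sign. By (G4) and scaling, there is a $k$-chain $w$ of degree $2n+1$ in the ball such that $\Psi_0z+\partial_0w$ has action at most $b\,c_k^{\rm loc}(\xi)+O(b^2)$.

Let $w_i$ be its copy in the $i$th ball of $M$. The cycle $\Psi e+\partial\sum n_iw_i$ represents $[M]$. It equals
$$\sum n_i(\Psi_0z_i+\partial_0w_i)$$
up to terms of action at most $-\hbar/3$. Hence $c_k(H^1)\le b\,c_k^{\rm loc}(\xi)+O(b^2)$. All the estimates are independent of $k$. ∎

## 6. Proof of Theorem B

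A *box* is a subset $B=D\times D$ of a Darboux chart, where $D$ has radius $\rho$ and the chart contains the concentric ball of radius $5n\rho$.

**Proposition 6.1.** *Let $B$ be a box, $u$ a bump function on $D$, and $G(x,y)=u(x)u(y)$. Let $G'\ge0$ be a smooth function on $M$ equal to $1$ on $B$. For every $\varepsilon>0$ there is $C$ with the following property. For every $a>0$ there is $g\in\mathcal H$ with $\operatorname{len}g\le Ca$ and*
$$aG-\varepsilon a\preceq_{\mathbb F_p}g\preceq_{\mathbb F_p}aG'+\varepsilon a,\qquad-\varepsilon a\preceq_kg\preceq_k\varepsilon a\quad(k\ne\mathbb F_p).$$

*Proof.* Take $h,\pi,\mu$ from Proposition 4.4, with $\delta=\varepsilon/4$. They do not depend on $a$.

**Step 1: a set of small displacement energy.** Choose $\kappa>0$ with $3n\rho\kappa\le\varepsilon a/2$. Let $y_1,\dots,y_m$ be the points of $\kappa\mathbb Z^n\cap D$, and put
$$U=B\setminus\bigcup_i\{y=y_i\}.$$

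Let $K\subset U$ be compact. Smooth the function $\operatorname{dist}(\cdot,2\kappa\mathbb Z)$ very near its corners, obtaining $w$ with $0\le w\le\kappa$ and $|w'|\le1$. Let $F(y)$ be $3\rho$ times the sum of the values of $w$ on the coordinates of $y$.

If the smoothing region is small enough, then at every point of $K$ some partial derivative of $F$ has absolute value $3\rho$. The time-one map $(x,y)\mapsto(x-\nabla F(y),y)$ therefore moves $K$ out of $B$. We can cut $F$ off inside the chart without affecting this. By (2.1),
$$-\varepsilon a/2\preceq_k\psi\preceq_k\varepsilon a/2\qquad\text{for all }\psi\in\mathcal H_c(U)\text{ and all }k.\tag{6.1}$$

**Step 2: inserting the local construction.** Let $b=a/N$, with $N$ a large integer. Define
$$(\iota\xi)(t,x,y)=\sum_ib\,\xi\big(t,x,(y-y_i)/b\big).$$
For small $b$, this is a homomorphism from the group generated by $h,\pi,\mu$ to $\mathcal H_c(B)$.

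The maps $(x,y-y_i)\mapsto(\sqrt b\,x,(y-y_i)/\sqrt b)$ are realized on the supports by a single Hamiltonian diffeomorphism of $M$. This is because the traces of the corresponding linear isotopies are disjoint for small $b$. That diffeomorphism conjugates $\iota\xi$ to the Hamiltonian $\xi_b$ of Lemma 5.1, with centres $(0,y_i)$. Hence, for large $N$ and all $k$,
$$\iota\mu_k-2\delta b\preceq_k\iota h\preceq_k(\iota\mu_k)(\iota\pi)+2\delta b.\tag{6.2}$$

Choose $v\in C_c^\infty(D)$ with $u\le v\le1$ and $v=1$ near every $y_i$. Put $G^\sharp=u(x)v(y)\ge G$, and define
$$\pi_0=(\iota\mu)^{-1}(bG^\sharp),\qquad\pi_1=(\iota\pi)\pi_0,\qquad g=\big((\iota h)\pi_0\big)^N .$$
For small $b$, both $\iota\mu$ and $bG^\sharp$ equal $bu(x)$ along all trajectories starting in $\{|y-y_i|<b\}$. Thus $\pi_0$ and $\pi_1$ belong to $\mathcal H_c(U)$. Also,
$$\operatorname{len}g\le a(\operatorname{len}h+2).$$

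**Step 3: the inequalities.** If $k\ne\mathbb F_p$, then $\mu_k=0$, and (6.2) gives
$$\pi_0^N-2\delta a\preceq_kg\preceq_k\pi_1^N+2\delta a .$$
Now apply (6.1).

If $k=\mathbb F_p$, we use $(\iota\mu)\pi_0=bG^\sharp$ and $\iota\mu\le bG'$. Then (6.2) gives
$$aG^\sharp-2\delta a\preceq_kg\preceq_k\big((bG')\pi_1\big)^N+2\delta a .$$
Since $G'$ is constant on $B$, the Hamiltonian $bG'$ commutes with $\pi_1$. The right side is therefore $(aG')\pi_1^N+2\delta a$, and (6.1) completes the proof. ∎

*Proof of Theorem B.* The Hamiltonians $H$ for which the conclusion holds for every $\varepsilon$ form a subgroup of $\mathcal H$. We will use that, for fixed autonomous $F_i$, the group product satisfies
$$(tF_1)\cdots(tF_r)=t\sum F_i+O(t^2)\tag{6.3}$$
uniformly as $t\to0$.

First let $H\ge0$ be autonomous. There are finitely many boxes, functions $G_i,G_i'$ as in Proposition 6.1, and weights $a_i>0$, such that
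$$H-\varepsilon\le\sum a_iG_i\le\sum a_iG_i'\le H+\varepsilon .$$
To obtain them, use a partition of unity to work in Darboux charts. Take a small box $B$, and take $G,G'$ close in $L^1$ to its indicator function and supported near it. The convolutions of $H$ with $G/\operatorname{vol}B$ and $G'/\operatorname{vol}B$ are then uniformly close to $H$. Approximate both by Riemann sums.

Apply Proposition 6.1 with $a=a_i/N$ and error parameter $\varepsilon/\sum_j a_j$, obtaining $g_i$. Put $g=(g_1\cdots g_r)^N$. Then $-\varepsilon\preceq_kg\preceq_k\varepsilon$ for $k\ne\mathbb F_p$. By (6.3),
$$H-2\varepsilon-O(1/N)\preceq_{\mathbb F_p}g\preceq_{\mathbb F_p}H+2\varepsilon+O(1/N).$$
Since $\varepsilon$ is arbitrary, the theorem holds for nonnegative autonomous $H$. Subtracting constants gives it for all autonomous $H$.

A general $H$ has the same homotopy class and mean as the product, in time order, of its $N$ pieces $\frac1NH_{(j+t)/N}$. Each piece is within $O(N^{-2})$ of an autonomous Hamiltonian. So, in every $\preceq_k$, $H$ is within $O(1/N)$ of a product of autonomous Hamiltonians. The theorem follows. ∎

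## 7. Loops and the proof of Theorem A

Call a prime $p$ *good* if $H_*(M;\mathbb Z)$ has no $p$-torsion. All but finitely many primes are good. The next lemma uses the integrality of the action of loops on Floer homology introduced by Seidel [Se].

**Lemma 7.1.** *Let $p$ be good and $\{k,k'\}=\{\mathbb Q,\mathbb F_p\}$. If $\Gamma\in\mathcal H$ has time-one map the identity, then*
$$c_k(\Gamma)+c_{k'}(\Gamma^{-1})\ge0 .$$

*Proof.* We may assume $\Gamma$ is periodic in time. Its orbits form a connected Morse–Bott family parametrized by $M$. They are contractible, since Floer homology is nonzero. Transporting one capping along paths in $M$ gives them all the same action $A$.

Let $H$ be the group product $\Gamma\,(\eta f)$, where $f$ is Morse and $\eta>0$ is small, perturbed slightly for regularity. Its orbits have actions $A+O(\eta)$.

By Gromov compactness, there is $\hbar>0$, independent of small $\eta$, such that trajectories of energy less than $\hbar$ have no bubbles and stay near the Morse–Bott family. By (F2),
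$$\partial=\partial_0+T^{\hbar/2}\partial_1,$$
where $\partial_1$ has nonnegative exponents and $\partial_0$ is the integral local Floer differential of that family.

The homology of $\partial_0$ is $H_*(M;\mathbb Z)$, up to a degree shift. Indeed, local Floer homology is independent of the almost complex structure. For $J_t=(\phi_\Gamma^t)_*J$, the substitution $v\mapsto(\phi_\Gamma^t)^{-1}v$ identifies it with the Morse homology of $f$.

Work over $R=\mathbb Z_{(p)}$, and let $r=\operatorname{rank}H_*(M)$. Since $p$ is good, the complex with differential $\partial_0$ splits into $R^r$ and elementary acyclic pairs. The pivots of those pairs remain units in the subring $\Lambda_R^{\ge0}$ of series with nonnegative exponents.

Gaussian elimination over $\Lambda_R^{\ge0}$ therefore splits $CF(H)$ into elementary acyclic pairs and a complex of rank $r$. The differential of the latter is zero, because its homology over $\Lambda_{\mathbb Q}$ has dimension $r$. The change of basis preserves valuations over both fields.

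In this basis, the PSS map is a matrix $S\in GL_r(\Lambda_R)$. For either field $k$,
$$c_k(a,\Gamma)=A-\operatorname{val}(S_ka)+O(\eta),$$
where $S_k$ is the image of $S$ over $\Lambda_k$ and the error is uniform in $a$. On the other hand, (F3) gives
$$-\operatorname{val}a-c_k(\Gamma^{-1})\le c_k(a,\Gamma)\le-\operatorname{val}a+c_k(\Gamma).$$
Apply the right inequality over $k$ to the basis vectors. Apply the left one over $k'$ to the columns of $S_{k'}^{-1}$. Taking determinants, we obtain
$$\operatorname{val}\det S_k\ge r\big(A-c_k(\Gamma)\big)-O(\eta),$$
$$-\operatorname{val}\det S_{k'}\ge-r\big(A+c_{k'}(\Gamma^{-1})\big)-O(\eta).$$

Since $\det S$ is a unit of $\Lambda_R$, its leading coefficient is a unit of $R$. So its valuation is the same over $\mathbb Q$ and $\mathbb F_p$. Add the two inequalities and let $\eta\to0$. ∎

**Corollary 7.2.** *Let $p,k,k'$ be as above. If $w\in\mathcal H$ has time-one map $\varphi$, then*
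$$\|\varphi\|\ge\gamma_{\mathbb Z}(\varphi)\ge-c_k(w)-c_{k'}(w^{-1}).$$

*Proof.* Let $K$ be any Hamiltonian generating $\varphi$. Lemma 7.1 for $K^{-1}w$, together with the triangle inequality, gives
$$0\le c_k(K^{-1})+c_k(w)+c_{k'}(w^{-1})+c_{k'}(K).$$
Now use $c_k(K^{-1})+c_{k'}(K)\le c_{\mathbb Z}(K^{-1})+c_{\mathbb Z}(K)\le\operatorname{len}K$. ∎

*Proof of Theorem A, part 2.* Choose distinct good primes $p_1,\dots,p_m$. Apply Theorem B to $p_i$, with $H=1$ and $\varepsilon=1/(4m)$, obtaining $g_i$. Let $\varphi_i$ be its time-one map.

Put $d=a-a'$. The map $\Phi(a)\Phi(a')^{-1}$ is generated by a product $w$ of conjugates of $g_1^{d_1},\dots,g_m^{d_m}$. Conjugation invariance of the Hofer norm gives the upper bound, with $C=\sum\|\varphi_i\|$.

With $\eta=|d|_\infty/4$, we have
$$-\eta\preceq_{\mathbb Q}w\preceq_{\mathbb Q}\eta,\qquad d_i-\eta\preceq_{\mathbb F_{p_i}}w\preceq_{\mathbb F_{p_i}}d_i+\eta .$$
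Corollary 7.2, applied with both orders of the two fields, gives
$$\gamma_{\mathbb Z}\big(\Phi(a)\Phi(a')^{-1}\big)\ge|d_i|-2\eta .$$
Choose $i$ maximizing $|d_i|$. This proves part 2. In particular, the Hofer diameter is infinite. ∎

*Proof of Theorem A, part 1.* The stable norm $\|\varphi\|_{\rm st}=\lim\|\varphi^N\|/N$ is 1-Lipschitz for the Hofer metric, by bi-invariance. So the undistorted elements form an open set.

Fix a good prime $p$. Choose $r$ boxes whose functions $G_i$ satisfy $\sum G_i\ge1$. Apply Proposition 6.1 to each, with $\varepsilon=1/(8r)$ and a small $a>0$. Let $g$ be the product of the resulting Hamiltonians. By (6.3), for small $a$,
$$\operatorname{len}g=O(a),\qquad g\preceq_{\mathbb Q}a/8,\qquad a/2\preceq_{\mathbb F_p}g .$$
Let $\psi$ be the time-one map of $g$.

For any $\varphi\in\mathrm{Ham}(M)$, the map $(\varphi\psi)^N\varphi^{-N}$ is generated by a product $w$ of $N$ conjugates of $g$. Thus $c_{\mathbb Q}(w)\le Na/8$ and $c_{\mathbb F_p}(w^{-1})\le-Na/2$. By Corollary 7.2, its Hofer norm is at least $3Na/8$. Therefore
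$$\|\varphi\psi\|_{\rm st}+\|\varphi\|_{\rm st}\ge3a/8>0 .$$
So at least one of $\varphi$ and $\varphi\psi$ is undistorted. Since $\|\psi\|=O(a)$ is arbitrarily small, the undistorted elements are dense. ∎
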